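\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\title{On the Solutions of Algebraic Difference Equations Which Can Be Continued around Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

It has been known since the work of \textsc{Stirling} and \textsc{Euler} that a series in descending powers of $x$ which formally satisfies a difference equation may diverge. Divergence is so much the rule that \textsc{N\"orlund} worked with factorial series instead.\footnote{N. E. N\"orlund: \emph{Vorlesungen \"uber Differenzenrechnung}, Berlin, 1924.} The problem arises of determining all cases in which such a series does converge. We solve it here for the general algebraic difference equation
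\begin{equation}\label{eq}
P\bigl(x,f(x+c_0),f(x+c_1),\dots,f(x+c_m)\bigr)=0 .
\end{equation}
Here $P$ is a nonzero polynomial in its last $m+1$ arguments, and the \emph{steps} $c_0,\dots,c_m$ are arbitrary distinct complex numbers. They need not be commensurable, nor lie on one line.

If the equation is linear, or more generally can be solved rationally for a term whose step is a corner of the convex hull of the steps, the answer is classical. The equation then continues a solution which is meromorphic at infinity to a single-valued function in the whole plane, so that the solution is rational. For a general equation this argument breaks down, since every application of the equation may create new branches. The heart of the problem is to show that their number nevertheless stays finite.

I have not found the general problem solved in the literature. The equation $f(x+1)=\Phi(f(x))$ belongs to the theory of fractional iteration, where the convergence question for rational $\Phi$ was decided by \textsc{Szekeres} and \textsc{Baker}.\footnote{G. Szekeres: ``Fractional iteration of entire and rational functions'', and I. N. Baker: ``Fractional iteration near a fixpoint of multiplier 1'', both in J. Austral. Math. Soc., Vol.~4 (1964). For further classes of functions see I. N. Baker: ``Non-embeddable functions with a fixpoint of multiplier 1'', Math. Z., Vol.~99 (1967).} For integer steps, \textsc{G\'erard} and \textsc{Lutz}, and for linear equations \textsc{Barkatou} and \textsc{Duval}, bounded the coefficients of formal solutions from above, and \textsc{Immink} constructed analytic solutions having these series as asymptotic expansions.\footnote{R. G\'erard, D. A. Lutz: ``Maillet type theorems for algebraic difference equations'', Kumamoto J. Math., Vol.~3 (1990). A. Barkatou, A. Duval: ``Sur les s\'eries formelles solutions d'\'equations aux diff\'erences polynomiales'', Ann. Inst. Fourier, Vol.~44 (1994). G. K. Immink: \emph{Asymptotics of Analytic Difference Equations}, Lecture Notes in Math.~1085 (1984), and Asymptotic Analysis, Vol.~50 (2006), pp.~205--237.} Galois theory can show that a function satisfies no equation \eqref{eq} with commensurable steps, provided that it is known to satisfy some \emph{linear} equation. \textsc{Di Vizio}, \textsc{Hardouin} and \textsc{Wibmer} gave such criteria for solutions of linear differential equations, and \textsc{Adamczewski}, \textsc{Dreyfus}, \textsc{Hardouin} and \textsc{Wibmer} treated solutions of linear difference equations with an independent step.\footnote{``Difference algebraic relations among solutions of linear differential equations'', arXiv:1310.1289; ``Algebraic independence and linear difference equations'', arXiv:2010.09266.} No auxiliary equation will be assumed below.

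By a \emph{sector} we mean a region $|x|>R$, $\alpha<\arg x<\beta$ on the Riemann surface of the logarithm; its opening is $\beta-\alpha$. A function satisfies \eqref{eq} in a sector if it does so for large $|x|$ in every closed subsector. In \S\S 1 and 2 we prove the following theorem.

\medskip
I. \emph{Let $f$ be meromorphic in a sector of opening greater than $2\pi$, and satisfy there an equation \eqref{eq} whose coefficients are meromorphic in the plane. Then $f$ is algebraic over the field of functions meromorphic in the plane.}
\medskip

From it we derive in \S\S 3 and 4 the solution of the problem, together with a lower bound for the speed of divergence.

\medskip
II. \emph{Let the formal series
$$f=\sum_{n\ge n_0}a_nx^{-n/p}\qquad(a_n\in\C,\ p\text{ a positive integer})$$
satisfy an equation \eqref{eq} whose coefficients are rational functions of $x$. Then}
\begin{itemize}
\item \emph{either $f$ is the expansion of an algebraic function of $x$;}
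\item \emph{or $f$ diverges, and indeed}
$\displaystyle\ \limsup_{n\to\infty}\frac{p\log|a_n|}{n\log n}\ge 1 .$
\end{itemize}

In particular: \emph{if $f$ is any transcendental function holomorphic at infinity, then all its translates $f(x+c)$, $c\in\C$, are algebraically independent over $\C(x)$.} Examples will show that neither the opening $2\pi$ in I nor the constant $1$ in II can be improved.

Two devices in the proof are those used by \textsc{Koebe} for functions with an algebraic addition theorem: the continuation of a function by its own functional equation into ever larger regions, with finitely many branches in each, and the passage to the symmetric functions of the branches once their number is bounded.\footnote{P. Koebe: ``\"Uber diejenigen analytischen Funktionen eines Arguments, welche ein algebraisches Additionstheorem besitzen'', in \emph{Mathematische Abhandlungen, H. A. Schwarz gewidmet}, 1914, \S 1.} The bound itself rests on the fact that a certain finite orbit cannot grow indefinitely. This idea comes from the theory of tidy subgroups of \textsc{Willis} and its counterpart for difference fields, due to \textsc{Chatzidakis} and \textsc{Hrushovski}.\footnote{G. Willis: ``The structure of totally disconnected, locally compact groups'', Math. Ann., Vol.~300 (1994). Z. Chatzidakis, E. Hrushovski: ``An invariant for difference field extensions'', arXiv:0902.0844, \S 1.} The results of the latter authors concern one automorphism and extensions of finite transcendence degree. In our case the steps may generate a dense subgroup of $\C$, and the equation does not bound the transcendence degree of the translates, so we shall argue directly with paths.

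The paper is divided as follows.

\S 1 The continuation of a solution over the whole plane, and the permutations of its branches.

\S 2 Proof that the number of branches is finite.

\S 3 The solutions which are given by a convergent series, or which grow at most like a power in every sector.

\S 4 Transition to series which are not assumed to converge.

\S 5 The corresponding theorem for equations with multiplicative steps.

\section{The continuation of a solution over the whole plane, and the permutations of its branches.}

Let $\M$ be the field of functions meromorphic in the plane. Let $f$ be as in I, and let the coefficients of $P$ lie in $k$, where $k=\M$ or $k=\C(x)$. Let $\Lambda$ be the additive group generated by the steps.

We replace $x$ by $e^{i\theta}x$, where $\theta$ is close to the bisecting direction of the sector and avoids a countable set of values. In this way we arrange that $f$ is meromorphic in a sector
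$$\Sigma:\quad |x|>R,\quad |\arg x|<\pi+\delta\qquad(\delta>0),$$
and that distinct elements of $\Lambda$ have distinct real parts. We order $\Lambda$ by the real part. From now on we use of $k$ only that it is a subfield of $\M$ invariant under translations.

Let $H$ be the half-plane $\re x>R$ in $\Sigma$ on which $|\arg x|<\pi/2$. For $\lambda\in\Lambda$ the function
$$f_\lambda(x)=f(x+\lambda)$$
is meromorphic in $H-\lambda$. For real $t$ put
$$K_t=k\bigl(f_\lambda:\ \lambda\in\Lambda,\ \re\lambda\ge t\bigr).$$
This is a field of functions meromorphic in the half-plane $\re x>R-t$.

From $f_{c_0},\dots,f_{c_m}$ we select a minimal family which is algebraically dependent over $k$. Each of its members is algebraic over the field generated by the others. We apply this to the member with the smallest step and translate. It follows that $f_0$ is algebraic over $K_d$ for some $d>0$. Translating again, we see that $K_t$ is algebraic over $K_{t+d}$ for every $t$. Hence
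\begin{equation}\label{alg}
f_0\ \text{is algebraic over}\ K_t\ \text{for every}\ t .
\end{equation}

Consequently the continuation of $f$ from $H$ within any half-plane $\re x>R-t$ yields a branched covering of that half-plane with finitely many sheets, on which $f$ is meromorphic. The union of these coverings is the complete Riemann surface $S$ of $f$, algebraic branch points included. A connected component of the part of $S$ over a disc $B$ lies in one of these coverings, whose half-plane we may take to contain the closure of $B$. Thus:

\emph{Every connected component of the part of $S$ over a disc is a branched covering of this disc with finitely many sheets and finitely many branch points.}

Let $X$ be the set of all points $e+\lambda$, where $e$ lies under a branch point of $S$ and $\lambda\in\Lambda$. It is countable and invariant under $\Lambda$, but it may be dense. We fix a point $b$ with
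$$\re b>R+2$$
which is not in $X$ and lies on no line through two points of $X$. For $\lambda\in\Lambda$ let $E_\lambda$ be the set of all branches of $f(x+\lambda)$ at $x=b$, that is, of all meromorphic germs at $b$ obtained from $f_\lambda$ by analytic continuation. Let $E$ be the disjoint union of the sets $E_\lambda$. If $\re\lambda>-1$, then $b+\lambda\in H$, and $f_\lambda$ itself is a distinguished element of $E_\lambda$.

Let $\tau$ be a polygonal path from $b$ to a point $e\in X$ which meets $X$ only at its end. Given $g\in E$, we continue $g$ along $\tau$ until we are close to $e$, go once around $e$ on a small positively oriented circle, and return along $\tau$. By the property of $S$ just stated, the result is the same for all sufficiently small circles, though how small may depend on $g$. We obtain a permutation of $E$ which preserves each $E_\lambda$; its inverse is given by reversing the circle. We call it the \emph{turn with path $\tau$}. Let $G$ be the group generated by all turns. For $\sigma\in G$ we put
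$$\supp\sigma=\{\lambda\in\Lambda:\ \re\lambda>-1,\ \sigma f_\lambda\ne f_\lambda\}$$
and call this set the \emph{support} of $\sigma$. Evidently
\begin{equation}\label{supp}
\supp\sigma^{-1}=\supp\sigma,\qquad \supp\sigma\sigma'\subset\supp\sigma\cup\supp\sigma' .
\end{equation}
The group $G$ has three properties.

\medskip
(a) \emph{Every element of $G$ preserves all algebraic relations over $k$ among elements of $E$.}

For a relation involves only finitely many germs. On these, a product of turns and their inverses acts as continuation along one closed path, if the circles are chosen small enough. The coefficients of the relation are single-valued.

\medskip
(b) \emph{The group $G$ is transitive on $E_0$.}

Any two elements of $E_0$ lie in one component of the part of $S$ over a sufficiently large disc $B$. Let $e_1,\dots,e_n$ be the points under the branch points of this component. By the choice of $b$, the segments from $b$ to the $e_i$ have distinct directions and meet $X$ only at their ends. The loops around the $e_i$ along these segments generate the fundamental group of $B\setminus\{e_1,\dots,e_n\}$, and they act on the sheets of the component as the corresponding turns.

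\medskip
(c) \emph{Every element of $G$ has finite support.}

By \eqref{supp} it suffices to consider a turn. Let its path end at $e$ and lie in a disc $B$ with centre $b$. If $\re\lambda>-1$ and $|\lambda|$ is large, the disc $B+\lambda$ lies in the part $|\arg x|<\pi$ of $\Sigma$. Then $f_\lambda$ is meromorphic in $B$, and the turn fixes it. The remaining $\lambda$ with $\re\lambda>-1$ form a bounded set, so that the discs $B+\lambda$ lie in one disc $B'$. Since $B'\cap H$ is connected, the germs of $f|_H$ at the points $b+\lambda$ all belong to one component of the part of $S$ over $B'$. The turn can move $f_\lambda$ only if $e+\lambda$ lies under one of the finitely many branch points of this component. This leaves finitely many $\lambda$.

\section{Proof that the number of branches is finite.}

By (b), every branch of $f$ at $b$ has the form $\sigma f_0$ with $\sigma\in G$. We shall cancel the largest elements of the support of $\sigma$ one after another, as one cancels leading terms in the division of polynomials, without changing $\sigma f_0$.

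For $\lambda\ge0$ in $\Lambda$ let $G_\lambda$ be the subgroup of those $\sigma\in G$ which fix $f_\mu$ for all $\mu>\lambda$. By \eqref{alg} and (a), the orbit $G_0f_0$ is finite. We choose a finite set $\Gamma\subset G_0$ with
$$\Gamma f_0=G_0f_0 .$$
We write each element of $\Gamma$ as a product of turns and their inverses, and take a disc $B$ with centre $b$ which contains the paths of all these turns. By (c) there is a number $\varepsilon$ with $0<\varepsilon<1$ such that
\begin{equation}\label{gap}
\re\mu\le-\varepsilon\qquad\text{whenever }\gamma\in\Gamma,\ \mu\in\supp\gamma,\ \mu\neq0 .
\end{equation}

Next we fix $t>0$ so large that for every $\lambda\in\Lambda$ with $\re\lambda\ge t$ there is a polygonal path $\kappa_\lambda$ from $b$ to $b-\lambda$, avoiding $X$, with the following properties:
\begin{itemize}
\item[(i)] $\re x>\re(b-\lambda)-1$ at every point $x$ of $\kappa_\lambda$;
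\item[(ii)] the germ obtained by continuing $f_0$ along $\kappa_\lambda$ extends to a single-valued meromorphic function in the disc $B-\lambda$.
\end{itemize}
To see that this is possible, suppose first that $\im(b-\lambda)\ge0$. We go vertically from $b$ to the line $\im x=R+1$, follow this line to the left until the real part is $\re(b-\lambda)$, and go vertically to $b-\lambda$. For large $t$ this path stays in $\Sigma$, and it ends with an argument at most $\pi$. Since $\Sigma$ extends to the argument $\pi+\delta$ and the radius of $B$ is fixed, the disc $B-\lambda$ around the end point also lies in $\Sigma$ when $t$ is large. If $\im(b-\lambda)<0$, we use the line $\im x=-R-1$. A small deformation with fixed end points makes the path avoid the countable set $X$.

Let $\re\lambda\ge t$. We define a permutation $T_\lambda$ of $E$ by continuing a germ along $\kappa_\lambda$ and then substituting $x-\lambda$ for $x$. It maps $E_\mu$ bijectively onto $E_{\mu-\lambda}$. Put
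$$\sigma^\lambda=T_\lambda^{-1}\sigma T_\lambda .$$
If $\sigma$ is the turn with path $\tau$, then $\sigma^\lambda$ is the turn whose path is $\kappa_\lambda$ followed by $\tau-\lambda$. Likewise $T_\lambda\sigma T_\lambda^{-1}$ is the turn whose path is $\kappa_\lambda+\lambda$ traversed backwards, followed by $\tau+\lambda$. Hence $\sigma\mapsto\sigma^\lambda$ is an automorphism of $G$.

If $\re\mu>\re\lambda-1$, then by (i) the real part on $\kappa_\lambda+\mu$ exceeds $\re b-2>R$. This path therefore lies in $H$, and $T_\lambda f_\mu=f_{\mu-\lambda}$. Consequently
\begin{equation}\label{shift}
\mu\in\supp\sigma^\lambda\iff\mu-\lambda\in\supp\sigma\qquad(\re\mu>\re\lambda-1).
\end{equation}
In particular our automorphism maps $G_0$ onto $G_\lambda$. Since $T_\lambda f_\lambda=f_0$, it follows that
\begin{equation}\label{orbit}
G_\lambda f_\lambda=\{\gamma^\lambda f_\lambda:\ \gamma\in\Gamma\}.
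\end{equation}
From \eqref{gap}, \eqref{shift} and $\varepsilon<1$ we obtain
\begin{equation}\label{gap2}
\re\mu\le\re\lambda-\varepsilon\qquad\text{whenever }\gamma\in\Gamma,\ \mu\in\supp\gamma^\lambda,\ \mu\ne\lambda .
\end{equation}
Finally, by (ii), the germ $T_\lambda f_0$ is meromorphic in all of $B$. It is therefore fixed by every turn whose path lies in $B$, and so by every element of $\Gamma$. This means that
\begin{equation}\label{fix}
\gamma^\lambda f_0=f_0\qquad(\gamma\in\Gamma).
\end{equation}

Now let $\sigma\in G$. Suppose that its support is not empty and that its largest element $\lambda$ has $\re\lambda\ge t$. Then $\sigma^{-1}\in G_\lambda$, and by \eqref{orbit} there is a $\gamma\in\Gamma$ with $\gamma^\lambda f_\lambda=\sigma^{-1}f_\lambda$. We replace $\sigma$ by
$$\sigma'=\sigma\gamma^\lambda .$$
Then $\sigma'f_\lambda=f_\lambda$, and $\sigma'f_0=\sigma f_0$ by \eqref{fix}. Thus $\lambda$ has disappeared from the support. By \eqref{supp} and \eqref{gap2}, every element which has newly entered it has real part at most $\re\lambda-\varepsilon$.

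This replacement cannot be repeated indefinitely. Indeed, suppose that at some stage all elements of the support have real part at most $u$. By (c), only finitely many have real part greater than $u-\varepsilon$. As long as any of these remain, each replacement removes one of them and introduces no other. So after finitely many replacements either the process has stopped or $u$ can be lowered by $\varepsilon$; and the process stops once $u<t$.

We therefore arrive at an element of $G$ which has the same effect on $f_0$ as $\sigma$, and which fixes every $f_\mu$ with $\re\mu\ge t$. By (a), $\sigma f_0$ is a root of the minimal polynomial of $f_0$ over $K_t$, which exists by \eqref{alg}. The number $t$ does not depend on $\sigma$. By (b), all branches of $f$ at $b$ are roots of this one polynomial. Hence $S$ is a branched covering of the plane with finitely many sheets, and we have proved:

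\medskip
\emph{The function $f$ has only a finite number $h$ of branches. Their elementary symmetric functions $s_1,\dots,s_h$ are meromorphic in the whole plane and algebraic over $K_t$, and}
\begin{equation}\label{sym}
f^h-s_1f^{h-1}+\dots+(-1)^hs_h=0 .
\end{equation}

This contains theorem I. An opening of exactly $2\pi$ would not suffice. The function
$$f(x)=\sum_{n=0}^\infty(x+n)^{-3/2}$$
is holomorphic for $|\arg x|<\pi$ and satisfies $x^3\bigl(f(x)-f(x+1)\bigr)^2=1$. A circuit around $-n$ changes the sign of the term $(x+n)^{-3/2}$ alone, so that there are infinitely many branches.

\section{The solutions which are given by a convergent series, or which grow at most like a power in every sector.}

In this section and the next the coefficients of \eqref{eq} are rational functions.

Suppose that the series $f=\sum a_nx^{-n/p}$ converges for large $|x|$ and satisfies \eqref{eq}. Its sum is holomorphic in sectors of every opening, so \S 2 applies with $k=\C(x)$. Every translate of $f$ is again a convergent series in $x^{-1/p}$. Hence $K_t$, and with it each $s_j$, is algebraic over the field of germs meromorphic at infinity.

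The function $s_j$ thus satisfies a monic equation whose coefficients are meromorphic at infinity. Since $s_j$ is single-valued, this equation holds in a whole punctured neighbourhood of infinity. It shows that $s_j$ is bounded there by a power of $|x|$. As $s_j$ is meromorphic in the plane, it is rational, and \eqref{sym} gives:

\medskip
\emph{A convergent series in descending powers of $x^{1/p}$ which satisfies an equation \eqref{eq} with rational coefficients is an algebraic function of $x$.}
\medskip

The existence of a series need not be assumed. Let us call a function, holomorphic near the large positive real numbers, \emph{of moderate growth} if for every $A>0$ there are $R$ and $N$ such that it continues holomorphically to the sector $|x|>R$, $|\arg x|<A$, and is bounded there by $|x|^N$.

Let $f$ be of moderate growth and satisfy \eqref{eq}. The functions $f(e^{2\pi ij}x)$, $j=0,\dots,h$, defined for large positive $x$, all satisfy \eqref{sym}. Two of them must coincide. By analytic continuation $f(e^{2\pi ip}x)=f(x)$ for some integer $p\ge1$. Then $f(z^p)$ is single-valued near $z=\infty$ and bounded by a power of $|z|$, so that $f$ is a convergent series in $x^{-1/p}$. Therefore:

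\medskip
\emph{The translates $f(x+c)$, $c\in\C$, of a transcendental function of moderate growth are algebraically independent over $\C(x)$.}
\medskip

This can be applied to sequences. Let $f$ be transcendental and of moderate growth, and let $P$ be a nonzero polynomial in $m+2$ variables. Then $P(x,f(x),\dots,f(x+m))$ does not vanish identically, and after division by a power of $x$ it is bounded and holomorphic in a right half-plane. Its zeros satisfy the \textsc{Blaschke} condition, so the sum of the reciprocals of its large integer zeros converges. In particular:

\medskip
\emph{If $f$ is transcendental and of moderate growth, the sequence $u_n=f(n)$ satisfies no polynomial recurrence $P(n,u_n,\dots,u_{n+m})=0$ for all large $n$.}
\medskip

Examples are $\sqrt[n]{n}$, $\log\log n$, and the $n$-th positive root of $\tan x=x$. For \emph{linear} recurrences, results of this kind were obtained by \textsc{Flajolet}, \textsc{Gerhold} and \textsc{Salvy} and by \textsc{Bell}, \textsc{Gerhold}, \textsc{Klazar} and \textsc{Luca}; the latter also pass from the sequence to the function by considering zeros.\footnote{``On the non-holonomic character of logarithms, powers, and the $n$-th prime function'', arXiv:math/0501379; ``Non-holonomicity of sequences defined via elementary functions'', arXiv:math/0605142.}

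\section{Transition to series which are not assumed to converge.}

Let $f=\sum a_nx^{-n/p}$ be a formal solution of \eqref{eq}, the translates being expanded by the binomial theorem. Suppose that the upper limit in II is less than $1$. Then there are $C\ge1$ and $s$, with $\frac12<s<1$, such that
\begin{equation}\label{gev}
|a_n|\le C^n n^{sn/p}\qquad(n\ge1).
\end{equation}
By \S 3 it remains to prove that $f$ converges. We use two standard tools of the theory of \textsc{Gevrey} asymptotics: truncation near the smallest term, and the lemma of \textsc{Watson} quoted below.

We may take $P\in\C[x,y_0,\dots,y_m]$ of the least possible total degree in the $y_j$, and discard the steps whose variables do not occur. Then none of the series
$$\frac{\partial P}{\partial y_j}\bigl(x,f(x+c_0),\dots,f(x+c_m)\bigr)$$
is zero. If $m=0$, then $f$ is algebraic; so let $m\ge1$. Throughout, $x$ ranges over the Riemann surface of $x^{1/p}$, and $|x|$ is large. We put $\nu=1/s>1$, and call a function \emph{flat} if it is $O(e^{-a|x|^\nu})$ for some $a>0$.

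\medskip
We first construct an approximate solution. Let $F_N$ be the sum of the terms of $f$ with $n\le N$. By \eqref{gev} there is an $\eta>0$ such that $|a_nx^{-n/p}|\le e^{-n}$ for $1\le n\le\eta|x|^\nu$. Hence
\begin{equation}\label{tail}
|F_{N'}(x)-F_N(x)|\le e^{-N}\qquad\bigl(0\le N\le N'\le\eta|x|^\nu\bigr).
\end{equation}
Put
$$N(x)=\bigl\lfloor\eta(|x|/4)^\nu\bigr\rfloor,\qquad Y(x)=F_{N(x)}(x).$$
The function $Y$ is discontinuous along certain circles, but its jumps are flat. It has $f$ as its asymptotic expansion, uniformly in all directions. For its terms with $1\le n\le|x|^{1/2}$ are at most $(C|x|^{-1/(2p)})^n$, and by \eqref{tail} the later ones contribute $O(e^{-|x|^{1/2}})$.

Consider $Q_N(x)=P(x,F_N(x+c_0),\dots,F_N(x+c_m))$. Since $f$ is a formal solution, there is an integer $M$, independent of $N$, such that $x^{N/p-M}Q_N(x)$ is holomorphic for $|x|>\max|c_j|$, infinity included. If $\rho$ is large and $N\le\eta(\rho/2)^\nu$, then on $|x|=\rho$ we have $|F_N(x+c_j)|\le|F_0(x+c_j)|+1$ by \eqref{tail}. After enlarging $M$ we thus have $|Q_N|\le\rho^M$ on this circle. The maximum principle gives
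$$|Q_N(x)|\le|x|^M(\rho/|x|)^{N/p}\qquad(|x|\ge\rho).$$
We take $\rho=|x|/2$ and $N=N(x)$, and find that $Q_{N(x)}(x)$ is flat. By \eqref{tail} the differences $Y(x+c_j)-F_{N(x)}(x+c_j)$ are flat as well. Therefore
\begin{equation}\label{flat}
P\bigl(x,Y(x+c_0),\dots,Y(x+c_m)\bigr)\ \text{is flat.}
\end{equation}

\medskip
We next replace $Y$ by a holomorphic function in a sector of opening nearly $\pi$. Let $\theta$ be a direction for which $\ell(x)=\re(e^{-i\theta}x)$ takes distinct values at the steps. This excludes only finitely many directions. We renumber the steps so that $\ell(c_0)$ is the least of these values, and replace $x$ by $x-c_0$ in the equation. So we may assume
$$c_0=0,\qquad d=\min_{j\ge1}\ell(c_j)>0 .$$

Let $A(x)$ be the value of $\partial P/\partial y_0$ at the point $y_j=Y(x+c_j)$, $0\le j\le m$. Its asymptotic expansion is not zero. We enlarge $M\ge1$ so that $|A(x)|\ge|x|^{-M}$, and so that the first and second derivatives of $P$ with respect to the $y_j$ are at most $|x|^{M-1}$ within distance $1$ of this point. Suppose that $y_1,\dots,y_m$ are given with
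$$\Delta=\max_{j\ge1}|y_j-Y(x+c_j)|\le|x|^{-5M}.$$
In the disc $|y_0-Y(x)|\le|x|^{-2M}$ the map $y_0\mapsto y_0-P(x,y_0,\dots,y_m)/A(x)$ has derivative of modulus at most $\frac12$. By \eqref{flat} it moves the centre by at most a flat quantity plus $m|x|^{2M-1}\Delta$, which is less than half the radius. So $P=0$ has exactly one root $y_0=\Phi(x,y_1,\dots,y_m)$ in this disc. This root is simple, and for a suitable $a>0$
\begin{equation}\label{root}
|\Phi(x,y_1,\dots,y_m)-Y(x)|\le e^{-a|x|^\nu}+|x|^{2M}\Delta .
\end{equation}
The right side and the jumps of $Y$ are both small in comparison with the radius of the disc. The local holomorphic continuation of the root therefore stays in the disc. It follows that
$$(Ug)(x)=\Phi\bigl(x,g(x+c_1),\dots,g(x+c_m)\bigr)$$
is holomorphic in any open set in which the functions $g(x+c_j)$ are holomorphic and satisfy the condition on $\Delta$.

Choose $\beta>0$, as small as we please, with $\ell(c_j)\ge\beta|c_j|$ for all $j$. Let $V$ be the region around the direction $\theta$ in which
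$$\ell(x)>R,\qquad\ell(x)>\beta|x| .$$
Then $V+c_j\subset V$. Put $D=1+\max|c_j|$, choose $a'>0$ smaller than both $a$ and $\eta\bigl(d/(4D)\bigr)^\nu$, and let
$$\omega(x)=e^{-a'\ell(x)^\nu}.$$
We have $\ell(x+c_j)^\nu-\ell(x)^\nu\ge d\,\ell(x)^{\nu-1}$ for $j\ge1$. Because $\nu>1$, this grows faster in $V$ than any multiple of $\log|x|$. We can therefore take $R$ so large that for $x\in V$
$$\max_{j\ge1}\omega(x+c_j)\le|x|^{-5M},\qquad e^{-a|x|^\nu}+|x|^{2M}\max_{j\ge1}\omega(x+c_j)\le\omega(x).$$
By \eqref{root}, if $|g-Y|\le\omega$ at the points $x+c_1,\dots,x+c_m$, then $Ug$ is defined at $x$, and $|Ug-Y|\le\omega$ there.

Let $n$ be a large integer and $N=\lfloor\eta(nd/4)^\nu\rfloor$. If $x\in V$ and $|x|<n$, every point $z=x+c_{j_1}+\dots+c_{j_n}$ with $j_1,\dots,j_n\ge1$ satisfies $nd\le\ell(z)\le|z|\le nD$. By \eqref{tail} and the choice of $a'$,
$$|F_N(z)-Y(z)|\le e^{-N}\le\omega(z).$$
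Hence the $n$-th iterate $U^nF_N$ is holomorphic in the part $|x|<n$ of $V$, and differs there from $Y$ by at most $\omega$. By the theorem of \textsc{Montel}, a subsequence converges as $n\to\infty$ to a function $g_\theta$ holomorphic in $V$. The difference $g_\theta-Y$ is at most $\omega$, and so is flat in $V$. The region $V$ contains a sector with bisecting direction $\theta$ whose opening is as close to $\pi$ as we wish.

\medskip
Finally we go once around the Riemann surface of $x^{1/p}$ with finitely many admissible directions $\theta$. We take them so close together, and the openings so close to $\pi$, that any two consecutive sectors have in common a sector of opening greater than $\pi s=\pi/\nu$. There the difference of the two functions $g_\theta$ is holomorphic and flat. The lemma of \textsc{Watson}, a form of the \textsc{Phragm\'en--Lindel\"of} principle, states that a holomorphic function which is $O(e^{-a|x|^\nu})$, $a>0$, in a sector of opening greater than $\pi/\nu$ vanishes identically. So the $g_\theta$ are continuations of one another, and define a single-valued holomorphic function of $x^{1/p}$ in a punctured neighbourhood of infinity. It has the asymptotic expansion $f$ in all directions. Hence it has at most a pole at infinity, and $f$ is its convergent expansion. Together with \S 3 this proves:

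\medskip
\emph{A formal solution of an equation \eqref{eq} with rational coefficients which satisfies an estimate \eqref{gev} with $s<1$ is the expansion of an algebraic function.}
\medskip

This is theorem II. The constant $1$ in it is attained. The \textsc{Bell} numbers, defined by $B_0=1$ and $B_{n+1}=\sum_j\binom nj B_j$, give the solution
$$f=\sum_{n\ge0}B_nx^{-n-1}\qquad\text{of}\qquad xf(x)-f(x-1)=1 ,$$
and it is well known that $B_n^{1/n}\sim n/(e\log n)$. The same example shows that the second alternative in II cannot be strengthened, for $p=1$, to $\limsup(|a_n|/n!)^{1/n}>0$.

\section{The corresponding theorem for equations with multiplicative steps.}

Consider now an equation
\begin{equation}\label{mult}
P\bigl(z,\varphi(q_0z),\dots,\varphi(q_mz)\bigr)=0
\end{equation}
with rational coefficients and distinct positive numbers $q_j$. Here regularity at one of the two fixed points $0$ and $\infty$ does not force $\varphi$ to be algebraic, as the solution $e^z$ of $\varphi(2z)=\varphi(z)^2$ shows. Suppose, however, that $\varphi$ is meromorphic in a neighbourhood of the closed half-line $[0,\infty]$ on the sphere, and satisfies \eqref{mult} along it.

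The function $f(x)=\varphi(e^x)$ is meromorphic in the union of the two half-planes $|\re x|>R$ and a strip $|\im x|<\delta$. It satisfies an equation \eqref{eq} with the real steps $\log q_j$ and with coefficients in the field $k=\C(e^x)$, which is invariant under translations. Since $\Lambda$ is real, no rotation is needed. In \S\S 1 and 2 the part of $\Sigma$ outside $H$ was used in only two places. In (c) we needed $f_\lambda$ to be meromorphic in $B$ when $\re\lambda>-1$ and $|\lambda|$ is large; this now holds because $B+\lambda\subset H$. In \S 2 we needed the paths $\kappa_\lambda$. We now go from $b$ vertically to the real axis, along this axis to the left, and vertically to $b-\lambda$, and deform the path slightly as before. Then (i) holds, and so does (ii) for large $t$, since $B-\lambda$ lies in the half-plane $\re x<-R$. The result of \S 2 is therefore valid for $f$.

Since $f(x+2\pi i)=f(x)$ in $H$, these two functions have the same branches everywhere. So the symmetric functions have the period $2\pi i$, and $s_j(x)=r_j(e^x)$ with $r_j$ meromorphic for $0<|z|<\infty$. Each $r_j$ satisfies a monic equation whose coefficients are rational in $z$ and in finitely many functions $\varphi(qz)$, $q>0$. This equation holds near infinity, and by continuation along the half-line also near $0$. Its coefficients are meromorphic at both points. As in \S 3 it follows that $r_j$ is rational. By \eqref{sym} we have proved:

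\medskip
\emph{A function which is meromorphic along the closed half-line $[0,\infty]$ and satisfies an equation \eqref{mult} is algebraic. Equivalently, if $\varphi$ is transcendental and meromorphic along this half-line, the functions $\varphi(qz)$, $q>0$, are algebraically independent over $\C(z)$.}

\end{document}
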